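\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{question}{List decoding question}
\newtheorem*{mainresult}{Main result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vc}{\mathbf c}
\newcommand{\ve}{\mathbf e}
\newcommand{\vh}{\mathbf h}
\newcommand{\vu}{\mathbf u}
\newcommand{\vx}{\mathbf x}
\newcommand{\vy}{\mathbf y}
\newcommand{\vz}{\mathbf z}
\newcommand{\vT}{\mathbf T}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\wt}{\operatorname{wt}}
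\newcommand{\poly}{\operatorname{poly}}

\title{List Decoding Multivariate Multiplicity Codes\\ of Every Order on Product Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhandari, Harsha, Kumar and Sudan showed that multivariate multiplicity codes on arbitrary product sets can be list decoded up to their distance, provided that the multiplicity and the characteristic are both large. We remove the assumption on the multiplicity. For any fixed number of variables and any fixed $\eps>0$, we give a deterministic polynomial-time algorithm that list decodes a multiplicity code of any order $s\geq1$ and relative distance $\delta$ from a $\delta-\eps$ fraction of errors. The characteristic may be zero or any prime that is at least $\eps$ times the degree. The case $s=1$ is that of Reed-Muller codes on product sets, for which even efficient decoding up to the Johnson radius was an open problem of Kim and Kopparty. A second algorithm approaches the Johnson radius in every characteristic.

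The main algorithm builds on the hidden derivative method, recently introduced for Reed-Solomon codes by Brakensiek, Chen, Putterman, Zhang and Zheng. We attach differential equations to the axis-parallel lines of the grid, and show that equations valid on some lines lower the agreement needed to find equations on all the others. A constant number of rounds gives an equation satisfied by every close codeword.
\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ elements of a field $\F$. By the Schwartz-Zippel lemma, two distinct $k$-variate polynomials of degree at most $d$ take equal values on at most a $d/n$ fraction of the grid $S^k$. Dvir, Kopparty, Saraf and Sudan~\cite{DKSS} extended this to derivatives: the two polynomials have the same derivatives of all orders below $s$ on at most a $d/(sn)$ fraction of the grid. Correct derivatives at any larger fraction of the points therefore identify a polynomial. We ask whether the polynomial can be found when we are not told which points are correct.

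\begin{question}
Fix $k$ and $\eps>0$. At each point of $S^k$ we are given purported values for the derivatives of order less than $s$. Can we find, in polynomial time, all polynomials of degree at most $d$ that match these values on at least a $\frac{d}{sn}+\eps$ fraction of the points?
\end{question}

Bhandari, Harsha, Kumar and Sudan~\cite{BHKSu} answered this when the characteristic is zero or exceeds $d$, and $s$ is above a threshold depending on $k$ and $\eps$. For fixed $k$, their threshold grows like $(1/\eps)^{k^2+1}$. They left small multiplicities, and in particular $s=1$, as an open problem. We solve this problem.

\begin{mainresult}
The answer is yes for every $s\geq1$ and every set $S$, over any field whose characteristic is zero or at least $\eps d$.
\end{mainresult}

\subsection{Multiplicity codes}

The $k$-variate multiplicity code of order $s$ and degree $d<sn$, due to Kopparty, Saraf and Yekhanin~\cite{KSY}, has one coordinate for each point of $S^k$. A message is a polynomial of total degree at most $d$, and its symbol at a point lists its Hasse derivatives of order less than $s$ there. We call $\delta:=1-\frac d{sn}$ the relative distance of the code and $1-\sqrt{1-\delta}$ its Johnson radius. Taking $s=1$ gives Reed-Muller codes, and taking $k=s=1$ gives Reed-Solomon codes.

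For $k=1$, large $s$ and large characteristic, Kopparty~\cite{Kop} and Guruswami and Wang~\cite{GW} reached radius $\delta-\eps$. Kopparty, Ron-Zewi, Saraf and Wootters~\cite{KRSW} showed that the lists have constant size. For Reed-Solomon codes, the Johnson radius reached by Guruswami and Sudan~\cite{GS} stood until this year, when Brakensiek, Chen, Putterman, Zhang and Zheng~\cite{BCPZZ} reached $\delta-\eps$ over prime fields. Jeronimo~\cite{Jer} refined their method and obtained a list size independent of the field. Harsha, Kumar and Saptharishi~\cite{HKS} give an exposition of both works.

For $k\geq2$ and $S=\F_q$, the Johnson radius can be reached by passing to a univariate code over an extension field~\cite{PW,Kop}. That reduction is not available for a general set $S$. On general grids, Kim and Kopparty~\cite{KK} decoded Reed-Muller codes up to radius $\delta/2$, and asked for an algorithm that reaches the Johnson radius. Bhandari, Harsha, Kumar and Shankar~\cite{BHKSh} reached $\delta/2$ for all $s$ and all fields. To our knowledge, $\delta/2$ has remained the best radius on general grids when $s$ is below the threshold of~\cite{BHKSu}, except when $d$ is so small that direct multivariate interpolation applies~\cite{Sud,GS}.

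\subsection{Our results}

\begin{theorem}[Decoding up to the distance for all multiplicities]\label{thm:main}
For every integer $k\geq1$ and every $\eps\in(0,1)$ there is a constant $c$ with the following property. Let $s,n\geq1$ and $0\leq d<sn$, let $\F$ have characteristic zero or at least $\eps d$, and let $S\subseteq\F$ have size $n$.

Given a received word for the $k$-variate multiplicity code of order $s$ and degree $d$ on $S^k$, a deterministic algorithm finds all codewords with agreement at least $1-\delta+\eps$ using $O_{k,\eps}((sn)^c)$ operations in $\F$. In particular, there are $O_{k,\eps}((sn)^c)$ such codewords.
\end{theorem}

The bounds do not depend on the size of $\F$. The hypothesis on the characteristic is also weaker than in~\cite{BHKSu}. For instance, when $s$ is fixed the theorem covers every prime field $\F_p$ and every $d<sn$: we have $p\geq n>d/s$, so we can apply it with $\min(\eps,1/s)$ in place of $\eps$.

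Our second result holds over all fields. Its case $s=1$ answers the question of Kim and Kopparty.

\begin{theorem}[Decoding up to the Johnson radius in every characteristic]\label{thm:johnson}
Let $\F$ be any field, let $S\subseteq\F$ have size $n$, and let $k,s\geq1$, $0\leq d<sn$ and $\eps\in(0,1)$. A deterministic algorithm finds all codewords with agreement at least $\sqrt{1-\delta}+\eps$ using $(2ksn/\eps)^{O(k)}$ field operations and calls to a root finder for univariate polynomials over $\F$.
\end{theorem}

Over $\F_q$ and for fixed $k$, this is randomized time $\poly(s,n,1/\eps,\log q)$.

Recent lower bounds for Reed-Solomon codes limit how far either theorem can be improved. They apply to every $k$, by adding variables on which nothing depends. In fixed characteristic, lists can have size $n^{\Omega(\log n)}$ at constant rate and at a radius that exceeds the Johnson radius by $o(1)$~\cite{AGG,Zhu}. So Theorem~\ref{thm:main} needs some hypothesis on the characteristic, and the radius in Theorem~\ref{thm:johnson} cannot be increased in general. Over prime fields, Alrabiah, Goyal and Guruswami~\cite{AGG} construct lists of size $\Omega_\ell(n^\ell)$ with $\eps=\Omega(1/\ell^2)$, for every $\ell\geq2$. So the exponent $c$ must grow as $\eps\to0$, and the constant list size proved in~\cite{BHKSu} for large $s$ does not extend to $s=1$.

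\begin{remark}
The proofs apply unchanged to $S_1\times\dots\times S_k$ when all the $S_i$ have size $n$. If the sizes differ, let $n$ be the smallest and order each $S_i$ cyclically. Products of cyclic intervals of length $n$ cover all points equally often, so each codeword has at least its overall agreement on one of them. It suffices to decode each of these subgrids.
\end{remark}

\subsection{Further discussion and open problems}

\begin{description}
\item[The exponent:] Our constant $c$ is enormous, because each of $O(1/\eps)$ rounds greatly increases the order of the equations. We do not know its true size.
\item[Many variables:] As in~\cite{BHKSu}, the number of variables in Theorem~\ref{thm:main} is fixed. Theorem~\ref{thm:johnson} is polynomial in $(sn)^k$ even for growing $k$, as long as $n\geq k/\eps$. Is this possible at radius $\delta-\eps$?
\end{description}

\subsection*{Organization}
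Section~\ref{sec:overview} outlines the proofs and Section~\ref{sec:prelim} collects the tools. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Theorem~\ref{thm:johnson} in Section~\ref{sec:johnson}. Two ingredients of the first proof are deferred: a lemma on systems of differential equations to Section~\ref{sec:triangular}, and a count of monomials to Appendix~\ref{sec:count}.

\section{Proof overview}\label{sec:overview}

\subsection{Background and motivation}

The Reed-Solomon decoder of~\cite{BCPZZ} interpolates a polynomial $Q(x,Y_0,\dots,Y_{r-1})$ such that
\[
Q[f]:=Q(x,f,f',\dots,f^{(r-1)})
\]
vanishes to order $m$ wherever $f$ agrees with the received word. The derivatives of $f$ are not given. However, Taylor's formula expresses the known value $f(\theta)$ in terms of $f(x),f'(x),\dots$ up to an error divisible by $(x-\theta)^r$. With a suitable set of monomials, this relation saves so many constraints that the $Y$-degree of $Q$ can be barely larger than $m$. Then $Q[f]$ has degree about $md$, and slightly more than $d$ agreements force $Q[f]=0$.

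On a grid we can apply this to each axis-parallel line, but two difficulties arise. First, most lines may have too little agreement to be decoded. Second, the list on a good line may have polynomial size, so we cannot afford to guess the right member on many lines. Kim and Kopparty~\cite{KK} overcome the first difficulty in unique decoding: good lines reveal the leading coefficients of $f$, and subtracting these lowers the degree on the other lines. We use the same trade-off, but without recovering any coefficient of $f$ along the way.

\subsection{Theorem~\ref{thm:main}: propagating equations between lines}

Take $k=2$ and $s=1$, and call the lines $y=a$ rows.

\subsubsection*{Equations on some rows lower the degree on all rows}
Suppose each row carries a differential equation of constant order and degree, and $f$ satisfies it on a $\beta$ fraction of the rows. These rows depend on $f$ and are unknown to us. We ask that $Q[f]$ vanish to order $m$ along every row on which $f$ satisfies the equation.

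Our main observation is that this costs a negligible number of constraints. It suffices that each $Y$-derivative of $Q$ of order below $m$, and its low-order $y$-derivatives, vanish on all solutions of the row's equation. Each such requirement costs only $\poly(r)\cdot n$ constraints, because the $r$ derivatives of a solution are rational functions of constantly many of them. Meanwhile, the fraction of allowed $Y$-monomials that have degree below $m$ is smaller than every inverse polynomial in $r$. The saving is similar in spirit to the one that Parvaresh and Vardy~\cite{PV} obtain by interpolating in many variables.

Now $Q[f]$ has total degree about $md$ and a factor of degree $m\beta n$ in $y$ alone. So its degree in $x$ is at most about $m(d-\beta n)$.

\subsubsection*{Iterating}
Add the hidden derivative constraints for one chosen row. The restriction of $Q$ to that row is a new equation, which $f$ satisfies once it has slightly more than $d-\beta n$ agreements there. We do this for every row. By averaging, $\beta$ grows by $\eps/2$, simultaneously for all close $f$. After $O(1/\eps)$ rounds we have $\beta=1$, and one more interpolation gives $Q[f]=0$.

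For $s>1$, a line carries an equation for each transversal derivative of $f$, and we track the order up to which these equations hold. A similar graded bookkeeping appears in~\cite{BHKSh}.

\subsubsection*{Solving the equations}
We find one equation in each coordinate direction. A multivariate form of the power series method of~\cite{Kop} places their common solutions in families with constantly many parameters and polynomial degree, as Jeronimo~\cite{Jer} does in one variable. Such a family has only polynomially many patterns of agreement with the received word. We enumerate the patterns and interpolate from each.

\subsection{Theorem~\ref{thm:johnson}: vanishing everywhere in advance}

In $k$ variables, vanishing to order $m$ costs about $m^k/k!$ constraints. This is why direct generalizations of the Guruswami-Sudan algorithm fall short of the Johnson radius. We interpolate among polynomials that already vanish to a much larger order $t$ at every grid point. Raising the order from $t$ to $t+m$ then has a cost that is almost linear in $m$, and the univariate count reappears.

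\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $n=|S|$ and $\vx=(x_1,\dots,x_k)$. The sum of the coordinates of a vector $\ve$ is $|\ve|$, and $\overline\F$ is the algebraic closure of $\F$. For a polynomial $Q$ in variables $Y=(Y_0,Y_1,\dots)$, the Hasse derivative $Q^{[\vc]}$ is defined by
\begin{equation}\label{eq:taylor}
Q(Y+W)=\sum_{\vc}Q^{[\vc]}(Y)\,W^{\vc}.
\end{equation}
Running times count field operations, including tests for zero. A \emph{constraint} is a homogeneous linear equation over $\F$.

\subsection{Multiplicities and received words}
The multiplicity $\mult(f,\va)$ is the least degree of a monomial of $f(\va+\vx)$, and is infinite for $f=0$.

\begin{lemma}[multiplicity Schwartz-Zippel lemma~\cite{DKSS}]\label{lem:sz}
Every non-zero $f\in\F[x_1,\dots,x_k]$ satisfies $\sum_{\va\in S^k}\mult(f,\va)\leq n^{k-1}\deg f$.
\end{lemma}

Giving the Hasse derivatives of order less than $s$ at a point is the same as giving a Taylor polynomial. We therefore write a received word as $P=(P_{\va})_{\va\in S^k}$, where each $P_{\va}\in\F[\vx]$ has degree less than $s$. A polynomial $f$ \emph{agrees} with $P$ at $\va$ if $\mult(f-P_{\va},\va)\geq s$. Its \emph{agreement} $\alpha(f)$ is the fraction of such points.

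\subsection{Differential polynomials}
A differential polynomial in one unknown is an element $A$ of $\F[x,Y_0,Y_1,\dots]$. We write $A[g]$ for the result of replacing each $Y_j$ by the ordinary derivative $g^{(j)}$ with respect to $x$. The same notation applies when $A$ and $g$ contain further variables, which are treated as constants. For several unknowns $g_1,\dots,g_K$ we use blocks of variables $Z_i=(Z_{i,0},Z_{i,1},\dots)$. We say that $Y_j$ and $Z_{i,j}$ have order $j$.

The total derivative $\mathsf D$ is the derivation with $\mathsf Dx=1$, $\mathsf DY_j=Y_{j+1}$ and $\mathsf DZ_{i,j}=Z_{i,j+1}$. It satisfies $(\mathsf DA)[g]=(A[g])'$, and it raises neither the degree in $x$ nor the total degree in the other variables. If the $Y$-variables of $A$ have order at most $j$, then for $q\geq1$,
\begin{equation}\label{eq:prolong}
\mathsf D^qA=\frac{\partial A}{\partial Y_j}\,Y_{j+q}+(\text{terms whose $Y$-variables have order less than }j+q).
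\end{equation}

Let $A\in\mathcal R[Y_0,\dots,Y_{C-1}]$ have degree at most $C$, where $\mathcal R$ is a commutative ring. A \emph{descendant} of $A$ of order $j$ is obtained by taking the coefficient of a monomial in $Y_{j+1},\dots,Y_{C-1}$, and then differentiating fewer than $C$ times in $Y_j$. Its \emph{separant} is its partial derivative in $Y_j$. The number of descendants is bounded in terms of $C$, and forming them commutes with homomorphisms of $\mathcal R$.

\begin{lemma}\label{lem:simple}
Let $\mathcal R$ be a domain of characteristic zero or greater than $C$. If $A\neq0$ and $A(y)=0$ for some $y\in\mathcal R^C$, then some descendant of $A$ vanishes at $y$ while its separant does not.
\end{lemma}
\begin{proof}
Take the least $j$ for which $A(y_0,\dots,y_j,Y_{j+1},\dots,Y_{C-1})$ is zero. In $A(y_0,\dots,y_{j-1},Y_j,\dots,Y_{C-1})$, some monomial in $Y_{j+1},\dots,Y_{C-1}$ has a non-zero coefficient in $\mathcal R[Y_j]$. This coefficient has $y_j$ as a root, of some multiplicity $\nu\leq C$. After $\nu-1$ differentiations the root is simple.
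\end{proof}

\begin{definition}
A differential polynomial has \emph{complexity at most $C$} if its $Y$- or $Z$-variables have order less than $C$, its total degree in them is at most $C$, and its degree in $x$ is at most $Cn$.

A \emph{triangular system} is a sequence $A_1,\dots,A_K$ in which $A_i$ involves only $x,Z_1,\dots,Z_i$. A tuple $(g_1,\dots,g_K)\in\F[x]^K$ is a \emph{proper solution} if, for each $i$, we have $A_i[g_1,\dots,g_i]=0$, while substituting only $g_1,\dots,g_{i-1}$ in $A_i$ leaves a non-zero polynomial in $x$ and $Z_i$.
\end{definition}

The next lemma is a quantitative form of classical facts of differential algebra~\cite{Ritt}. We need its first bound to be polynomial in $L$ and linear in $n$. The proof is in Section~\ref{sec:triangular}.

\begin{lemma}[triangular systems]\label{lem:triangular}
For all $K,C$ there is a constant $\kappa$ such that the following holds in characteristic zero or greater than $C$. Suppose we are given a triangular system $A_1,\dots,A_K$ of complexity at most $C$.
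\begin{enumerate}
\item For each $L\geq2$, there are at most $L^{\kappa}n$ constraints on the differential polynomials $H$ of complexity at most $L$ in $K$ unknowns, which imply that $H[g_1,\dots,g_K]=0$ for every proper solution.
\item There is a non-zero differential polynomial $A$ in one unknown, of complexity at most $\kappa$, such that $A[g_K]=0$ for every proper solution.
\end{enumerate}
For fixed $K,C,L$, the constraints and $A$ can be computed in time $\poly(n)$.
\end{lemma}

\subsection{Computing zero patterns}
A \emph{zero pattern} of $\phi_1,\dots,\phi_N\in\F[u_1,\dots,u_w]$ is a set $\{i:\phi_i(\vu)=0\}$ with $\vu\in\overline\F^w$. The following lemma is known. The count is due to R\'onyai, Babai and Ganapathy~\cite{RBG}; for the enumeration see, for example,~\cite{KP}.

\begin{lemma}\label{lem:patterns}
Fix $w\geq1$. If the $\phi_i$ have degree at most $\Delta$, then there are at most $(N\Delta+1)^w$ zero patterns, and they can be listed deterministically in time $\poly(N,\Delta)$.
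\end{lemma}
\begin{proof}
For each pattern $I$, choose a witness $\vu_I$ and put $\Pi_I=\prod_{i\notin I}\phi_i$. Then $\Pi_I(\vu_J)\neq0$ exactly when $J\subseteq I$. So the $\Pi_I$ are linearly independent. They have degree at most $N\Delta$, which gives the count.

A set $I$ is a pattern exactly when the polynomials $\phi_i$ ($i\in I$) and $1-u_0\Pi_I$ have a common zero over $\overline\F$. We test this with Koll\'ar's effective Nullstellensatz~\cite{Kol}: polynomials of degree at most $\Delta'$, where $\Delta'\geq3$, in $w+1\geq2$ variables have no common zero if and only if $1$ is a combination of them with polynomial coefficients of degree at most $(\Delta')^{w+1}$. This is a linear system over $\F$ of polynomial size. Now list the patterns of $\phi_1,\dots,\phi_t$ for $t=1,\dots,N$ in turn, testing both extensions of each previous pattern.
\end{proof}

\section{List decoding for every multiplicity}\label{sec:main}

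We now prove Theorem~\ref{thm:main}. We may assume $k\geq2$, since the case $k=1$ follows by adding a variable on which the received word does not depend. Call $f$ \emph{close} if $\deg f\leq d$ and $\alpha(f)\geq\frac d{sn}+\eps$. We may assume $\frac d{sn}+\eps\leq1$, as otherwise nothing is close.

In Sections~\ref{sec:tables}--\ref{sec:round}, we treat $k$, $\eps$ and $s$ as constants. All implied constants and $o(\cdot)$ estimates are independent of $n$, $d$, $\F$ and $P$. In these sections the characteristic is zero or larger than a suitable constant. We return to large $s$ and to bounded characteristic afterwards.

\subsection{Tables of equations}\label{sec:tables}

Write $x=x_1$ and $\vy=(x_2,\dots,x_k)$. Each $\va\in S^{k-1}$ specifies a line $\vy=\va$, along which we expand
\[
f=\sum_{\ve\in\Z_{\geq0}^{k-1}}f_{\va,\ve}(x)\,(\vy-\va)^{\ve}.
\]
Let $\alpha_{\va}(f)$ be the fraction of $\theta\in S$ such that $f$ agrees with $P$ at $(\theta,\va)$. Its average over $\va$ is $\alpha(f)$.

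\begin{definition}
A \emph{table} consists of a non-zero differential polynomial $A_{\va,\ve}$ in one unknown for each $\va\in S^{k-1}$ and each $\ve$ with $|\ve|<s$. Its complexity is the largest complexity of an entry. The \emph{level} $v_{\va}(f)$ is the largest $v\in\{0,\dots,s\}$ such that $A_{\va,\ve}[f_{\va,\ve}]=0$ whenever $|\ve|<v$. The average of $v_{\va}(f)$ over $\va$ is denoted $\bar v(f)$.
\end{definition}

The algorithm computes tables. Levels appear only in the analysis.

Order $\Z^{k-1}$ first by coordinate sum and then lexicographically. This total order $\prec$ is invariant under translation. For a line $\va_0$ and an exponent $\ve_0$, define the truncation
\[
f_{\va_0,\preceq\ve_0}:=\sum_{\ve\preceq\ve_0}f_{\va_0,\ve}(x)\,(\vy-\va_0)^{\ve}.
\]

\subsection{The interpolation space}

Let $r$ be a large integer, to be chosen later. Asymptotic notation refers to $r\to\infty$. Put
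\[
\gamma=\frac{\eps}{2(k+3)},\qquad m=\lfloor(1-\gamma)r^2\ln r\rfloor,\qquad M=\lfloor(1+\gamma)r^2\ln r\rfloor,\qquad D=\lfloor\gamma m\rfloor\,n .
\]
For $\vb=(b_0,\dots,b_{r-1})$ let $\wt(\vb)=\sum_j(j+1)b_j$, and define
\[
B=\{\vb\in\Z_{\geq0}^r:\wt(\vb)\leq r^3,\ |\vb|\leq M\},\qquad V=\frac{r^{3r}}{(r!)^2}.
\]
Let $\mathcal Q$ be the span of the monomials $\vx^{\vu}Y^{\vb}$ with $\vb\in B$ and $0\leq u_i<D$ for all $i$. For large $r$ we have $M\leq(1+3\gamma)m$. Since $d<sn$, every $Q\in\mathcal Q$ and every $f$ of degree at most $d$ satisfy
\begin{equation}\label{eq:degree}
\deg Q[f]\leq kD+Md\leq m\bigl(d+(k+3)\gamma sn\bigr)=m\Bigl(d+\frac{\eps sn}2\Bigr).
\end{equation}

\begin{lemma}[counting monomials]\label{lem:count}
The following hold as $r\to\infty$.
\begin{enumerate}
\item $|B|\geq\gamma V/2$. Hence $\dim\mathcal Q\geq\gamma D^kV/2$.
\item For fixed $\ell\geq1$, the number of $\vb\in\Z_{\geq0}^r$ with $b_0=\dots=b_{\ell-1}=0$ and $\wt(\vb)\leq r^3+\ell m$ is $O(r^{-\ell-\gamma\ell}V)$.
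\item For every fixed $\lambda$, the number of $\vb\in B$ with $|\vb|<m$ is $o(r^{-\lambda}V)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{sec:count}. The weighted simplex and estimates like the first two items come from~\cite{BCPZZ,Jer,HKS}. The third item is what lets us pass information between lines. The next lemma adapts the hidden derivative argument of~\cite{BCPZZ} to the case where $\ell$ Taylor coefficients are known and depend on the parameters $\vy$.

\begin{lemma}[hidden derivatives]\label{lem:hidden}
Let $\theta\in\F$ and $1\leq\ell\leq s$. Let $\pi\in\F[x,\vy]$ have degree less than $\ell$ in $x$ and less than $s$ in $\vy$. There are $o(D^{k-1}mV)$ explicit constraints on $Q\in\mathcal Q$ which imply that $(x-\theta)^{\ell m}$ divides $Q[g]$, for every $g\in\F[x,\vy]$ with $g\equiv\pi\pmod{(x-\theta)^\ell}$.
\end{lemma}
\begin{proof}
Put $t=x-\theta$ and $h=g-\pi$. For $j<\ell$, the derivative $h^{(j)}$ vanishes at $\theta=x-t$. Expanding it around $x$ and multiplying by $t^j$ gives
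\[
\sum_{i=j}^{r-1}\frac{(-1)^{i-j}}{(i-j)!}\,t^ih^{(i)}\equiv0\pmod{t^r}.
\]
Solve these congruences for $j=\ell-1,\dots,0$ in turn. We get scalars $\lambda_{j,i}$, independent of $g$, such that $t^jh^{(j)}\equiv\sum_{i=\ell}^{r-1}\lambda_{j,i}t^ih^{(i)}\pmod{t^r}$. Also $h^{(i)}=g^{(i)}$ for $i\geq\ell$.

Let $\widetilde Q$ be obtained from $Q$ by substituting $x=\theta+t$ and
\begin{equation}\label{eq:subst}
Y_j=\pi^{(j)}+\sum_{i=\ell}^{r-1}\lambda_{j,i}\,t^{i-j}Y_i+t^{r-j}E_j\qquad(0\leq j<\ell),
\end{equation}
where the $E_j$ are new variables. Then $Q[g]$ is obtained from $\widetilde Q$ by setting $Y_i=g^{(i)}$ for $i\geq\ell$ and replacing the $E_j$ by suitable polynomials. It therefore suffices to require that every monomial $t^iE^{\vh}Y^{\vb}\vy^{\vu}$ with $i<\ell m$ have coefficient zero in $\widetilde Q$.

We count the monomials of this kind that can occur.
\begin{itemize}
\item There are $\ell m$ choices of $i$.
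\item Each coordinate of $\vu$ is less than $D+sM=O(D)$.
\item Each $E_j$ comes with at least $r-\ell$ factors of $t$. So each of the $\ell$ coordinates of $\vh$ is $O(m/r)=O(r\ln r)$.
\item In \eqref{eq:subst}, every increase in $\wt$ comes with an equal power of $t$. So $\wt(\vb)\leq r^3+\ell m$, and $b_0=\dots=b_{\ell-1}=0$.
\end{itemize}
By Lemma~\ref{lem:count}(2), the total is
\[
O\bigl(mD^{k-1}(r\ln r)^\ell\, r^{-\ell-\gamma\ell}V\bigr)=O\bigl((r^{-\gamma}\ln r)^\ell\bigr)\cdot D^{k-1}mV=o(D^{k-1}mV).\qedhere
\]
\end{proof}

\subsection{Interpolation step}

Let $I_{\va}$ be the ideal of $\F[x,\vy]$ generated by the coordinates of $\vy-\va$.

\begin{lemma}\label{lem:interp}
For every constant $C$ there is a constant $r$ with the following property. Given a table of complexity at most $C$, a line $\va_0\in S^{k-1}$ and an exponent $\ve_0$ with $|\ve_0|<s$, we can compute in time $\poly(n)$ a non-zero $Q\in\mathcal Q$ such that every $f\in\F[x,\vy]$ satisfies:
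\begin{enumerate}
\item[(i)] $Q[f]\in I_{\va}^{\,m\,v_{\va}(f)}$ for all $\va\in S^{k-1}$;
\item[(ii)] if $f$ agrees with $P$ at $(\theta,\va_0)$, then $(x-\theta)^{(s-|\ve_0|)m}$ divides $Q[f_{\va_0,\preceq\ve_0}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We enforce each property with $o(D^kV)$ constraints. By Lemma~\ref{lem:count}(1), a non-zero solution then exists once $r$ is a large enough constant. The system has $O(n^k)$ unknowns, and can be written down and solved in time $\poly(n)$.

\paragraph{Property (i).}
Let $\vT$ be a tuple of $k-1$ variables. Take $\va\in S^{k-1}$, $1\leq v\leq s$, $\vc\in B$ with $|\vc|<m$, and $\mu\in\Z_{\geq0}^{k-1}$ with $|\mu|<vm$. Consider the coefficient of $\vT^\mu$ in
\[
Q^{[\vc]}\Bigl(x,\ \va+\vT,\ \sum_{|\ve|<v}\vT^{\ve}Z_{\ve}\Bigr),
\]
where the last argument means that $Y_j$ is replaced by $\sum_{|\ve|<v}\vT^{\ve}Z_{\ve,j}$. This coefficient depends linearly on $Q$. For large $r$, it is a differential polynomial of complexity at most $r^3$ in at most $s^{k-1}$ unknowns. We impose on it the constraints of Lemma~\ref{lem:triangular}(1) for the system $(A_{\va,\ve}(x,Z_{\ve}))_{|\ve|<v}$. Every solution of this system is proper, since each equation is non-zero and involves only its own unknown.

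Over all choices of $\va,v,\vc,\mu$, the number of constraints is at most
\[
n^{k-1}\cdot s\cdot|\{\vc\in B:|\vc|<m\}|\cdot(sm)^{k-1}\cdot r^{3\kappa}n,
\]
where $\kappa$ depends on $C,k,s$ but not on $r$. By Lemma~\ref{lem:count}(3), this is $o(n^kV)$.

To verify (i), suppose $v=v_{\va}(f)\geq1$. Write $f=g+h$, where $g=\sum_{|\ve|<v}f_{\va,\ve}\,(\vy-\va)^{\ve}$. Then $h$ and all its $x$-derivatives lie in $I_{\va}^v$. By \eqref{eq:taylor},
\[
Q[f]=\sum_{\vc\in B}Q^{[\vc]}[g]\prod_j\bigl(h^{(j)}\bigr)^{c_j}.
\]
Only $\vc\in B$ occur, because $B$ is closed under decreasing coordinates. If $|\vc|\geq m$, the product lies in $I_{\va}^{vm}$. If $|\vc|<m$, our constraints give $Q^{[\vc]}[g]\in I_{\va}^{vm}$.

\paragraph{Property (ii).}
Put $\ell=s-|\ve_0|$. For $\theta\in S$, let $\pi_\theta$ be the remainder modulo $(x-\theta)^\ell$ of the truncation $(P_{(\theta,\va_0)})_{\va_0,\preceq\ve_0}$. Suppose $f$ agrees with $P$ at $(\theta,\va_0)$. For $\ve\preceq\ve_0$, the coefficient of $(\vy-\va_0)^{\ve}$ in $f-P_{(\theta,\va_0)}$ is divisible by $(x-\theta)^{s-|\ve|}$, and $s-|\ve|\geq\ell$. Hence $f_{\va_0,\preceq\ve_0}\equiv\pi_\theta\pmod{(x-\theta)^\ell}$.

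So (ii) follows if we impose the constraints of Lemma~\ref{lem:hidden} for every pair $(\theta,\pi_\theta)$. Since $nm=O(D)$, their number is $n\cdot o(D^{k-1}mV)=o(D^kV)$.
\end{proof}

Given a table, define
\[
u(f):=\frac dn+\frac{\eps s}2-\bar v(f).
\]

\begin{lemma}[the degree drops]\label{lem:drop}
Let $Q$ be as in Lemma~\ref{lem:interp}, and let $\deg f\leq d$. If $Q[f]\neq0$, then $\deg_xQ[f]\leq mn\,u(f)$.
\end{lemma}
\begin{proof}
Let $R(\vy)\neq0$ be the leading coefficient of $Q[f]$ as a polynomial in $x$. Property (i) gives $\mult(R,\va)\geq m\,v_{\va}(f)$ for all $\va\in S^{k-1}$. By Lemma~\ref{lem:sz} in $k-1$ variables, $\deg R\geq mn\,\bar v(f)$. Now use $\deg_xQ[f]+\deg R\leq\deg Q[f]$ and \eqref{eq:degree}.
\end{proof}

\subsection{Improving the table}\label{sec:round}

\begin{lemma}[one round]\label{lem:round}
For every constant $C$ there is a constant $C'$ with the following property. From a table of complexity at most $C$ we can compute, in time $\poly(n)$, a table of complexity at most $C'$ whose average level $\bar v'$ satisfies
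\[
\bar v'(f)\geq\min\Bigl(s,\ \bar v(f)+\frac{\eps s}2\Bigr)\qquad\text{for every close }f.
\]
\end{lemma}
\begin{proof}
Fix a line $\va_0$. We construct the new entries $A'_{\va_0,\ve_0}$ in increasing order of $\ve_0$. Let $Q$ be given by Lemma~\ref{lem:interp} for the old table, $\va_0$ and $\ve_0$. Expand
\begin{equation}\label{eq:H}
Q\Bigl(x,\ \va_0+\vT,\ \sum_{\ve\preceq\ve_0}\vT^{\ve}Z_{\ve}\Bigr)=\sum_\mu\vT^\mu H_\mu .
\end{equation}
Each $H_\mu$ is a differential polynomial of complexity at most $r^3$ in the blocks $Z_{\ve}$ with $\ve\preceq\ve_0$.

Call $\mu$ \emph{essential} if $H_\mu$ is not in the $\F(x)$-span of $\{H_{\mu'}:\mu'\prec\mu\}$. The $H_\mu$ lie in an $\F(x)$-space of constant dimension. So there are constantly many essential $\mu$, and we can find them in time $\poly(n)$ by computing minors of constant size. For each essential $\mu$, form the triangular system
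\begin{equation}\label{eq:system}
\bigl(A'_{\va_0,\ve}(x,Z_{\ve})\bigr)_{\ve\prec\ve_0},\quad H_\mu .
\end{equation}
Lemma~\ref{lem:triangular}(2) gives a non-zero equation for its last unknown. Let $A'_{\va_0,\ve_0}$ be the product of these equations over all essential $\mu$. There are constantly many $\ve_0$, so the new table has constant complexity.

In the following claim, $u(f)$ refers to the old table.

\begin{claim}\label{clm:line}
Let $\deg f\leq d$. If $(s-|\ve_0|)\,\alpha_{\va_0}(f)>u(f)$, then $A'_{\va_0,\ve_0}[f_{\va_0,\ve_0}]=0$.
\end{claim}

Assume the claim for now, and let $f$ be close. If $u(f)<0$, the claim makes every new level equal to $s$. Suppose $u(f)\geq0$. On each line the new level $v'_{\va}$ satisfies $(s-v'_{\va})\alpha_{\va}(f)\leq u(f)$. This is clear if $v'_{\va}=s$. Otherwise it follows from the claim, because some equation with $|\ve|=v'_{\va}$ fails. Therefore
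\[
v'_{\va}\geq v'_{\va}\,\alpha_{\va}(f)\geq s\,\alpha_{\va}(f)-u(f).
\]
Averaging over the lines gives $\bar v'(f)\geq\frac dn+\eps s-u(f)=\bar v(f)+\frac{\eps s}2$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:line}]
Write $g_{\ve}=f_{\va_0,\ve}$ and $\vT=\vy-\va_0$. We use induction on $\ve_0$. The hypothesis for $\ve_0$ implies the hypothesis for each $\ve\prec\ve_0$, so $A'_{\va_0,\ve}[g_{\ve}]=0$ for these $\ve$.

Substitute $g_{\ve}$ for the unknown $Z_{\ve}$ in \eqref{eq:H}, for all $\ve\prec\ve_0$. Call the result $\sum_\mu\vT^\mu\widehat H_\mu$, where $\widehat H_\mu$ involves only $x$ and $Z_{\ve_0}$. This polynomial arises from $Q$ by the substitution
\[
Y_j=\sum_{\ve\prec\ve_0}\vT^{\ve}g_{\ve}^{(j)}+\vT^{\ve_0}Z_{\ve_0,j},
\]
which is an invertible affine change of variables over $\F(x,\vT)$. So it is non-zero. Let $\nu$ be the least exponent with $\widehat H_\nu\neq0$. The map $H_\mu\mapsto\widehat H_\mu$ is $\F(x)$-linear, so $\nu$ is essential.

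Put $\phi=\widehat H_\nu[g_{\ve_0}]\in\F[x]$. In the ring of Laurent polynomials in $\vT$ over $\F[x]$, we have
\[
Q[f_{\va_0,\preceq\ve_0}]=\sum_{\mu\succeq\nu}\vT^\mu\widehat H_\mu[g_{\ve_0}],
\qquad
Q[f]=\sum_{\mu\succeq\nu}\vT^\mu\widehat H_\mu\Bigl[g_{\ve_0}+\sum_{\ve\succ\ve_0}\vT^{\ve-\ve_0}g_{\ve}\Bigr].
\]
Every exponent $\ve-\ve_0$ in the inner sum is $\succ\mathbf 0$. Hence $\phi$ is the coefficient of $\vT^\nu$ in both polynomials.

From the first polynomial and property (ii), $\phi$ vanishes to order $(s-|\ve_0|)m$ at $\alpha_{\va_0}(f)\,n$ points. From the second polynomial and Lemma~\ref{lem:drop}, either $\phi=0$ or $\deg\phi\leq mn\,u(f)$. The hypothesis of the claim therefore forces $\phi=0$.

Thus $(g_{\ve})_{\ve\preceq\ve_0}$ is a proper solution of \eqref{eq:system} with $\mu=\nu$. The corresponding factor of $A'_{\va_0,\ve_0}$ vanishes on $g_{\ve_0}$.
\end{proof}

\subsection{Close codewords satisfy an equation in every direction}

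From here on $s$ is arbitrary. We write $Q[f]_i$ for the substitution in which derivatives are taken with respect to $x_i$.

\begin{proposition}\label{prop:equations}
There are constants $C$ and $p_0\geq C$, depending only on $k$ and $\eps$, such that the following holds in characteristic zero or greater than $p_0$. In time $\poly(sn)$ we can compute non-zero $Q_1,\dots,Q_k\in\F[\vx,Y_0,\dots,Y_{C-1}]$, of degree at most $C$ in $Y$ and at most $Csn$ in $\vx$, such that $Q_i[f]_i=0$ for all $i$ and all close $f$.
\end{proposition}
\begin{proof}
By symmetry it suffices to treat $i=1$. Put $r_0=\lfloor(4k/\eps)^k\rfloor+1$ and $s_0=2r_0/\eps$.

\paragraph{The case $s<s_0$.}
Start from the table whose entries all equal $1$, in which all levels are zero. Apply Lemma~\ref{lem:round} $\lceil2/\eps\rceil$ times. In the final table every close $f$ has $\bar v(f)=s$. Since $d/n+\eps s\leq s$, this gives $u(f)<0$. Apply Lemma~\ref{lem:interp} once more, with any $\va_0$ and $\ve_0$. By Lemma~\ref{lem:drop}, $Q[f]=0$ for every close $f$. There are finitely many $s<s_0$, so all the constants, including the lower bound on the characteristic, depend only on $k$ and $\eps$.

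\paragraph{The case $s\geq s_0$.}
Here the linear interpolation of~\cite{GW,BHKSu} suffices. Take $Q=\sum_{j<r_0}q_j(\vx)Y_j$, where the $q_j$ have individual degrees less than $D_0=\lceil\eps sn/(4k)\rceil$. Require $\mult(Q[P_{\va}],\va)\geq s-r_0$ for all $\va\in S^k$. These are at most $(sn)^k<r_0D_0^k$ constraints, so there is a non-zero solution.

Let $f$ be close. Then $Q[f]=Q[P_{\va}]+Q[f-P_{\va}]$ has multiplicity at least $s-r_0$ at each point of agreement. Its degree is at most $d+\eps sn/4$, whereas
\[
(s-r_0)\,\alpha(f)\,n\geq d+\eps sn-r_0n\geq d+\eps sn/2.
\]
By Lemma~\ref{lem:sz}, $Q[f]=0$.
\end{proof}

\subsection{Solving the equations}

A \emph{family} with $w$ parameters and degree $\Delta$ is a polynomial $\Phi\in\F[u_1,\dots,u_w,\vx]$ of degree at most $\Delta$ in $\vu$ and at most $d$ in $\vx$. Its \emph{members} are its specializations at points $\vu\in\overline\F^w$.

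\begin{lemma}\label{lem:families}
Let $Q_1,\dots,Q_k$ be as in Proposition~\ref{prop:equations}, and assume also that the characteristic is zero or at least $\eps d$. In time $\poly(sn)$ we can compute $O_{k,\eps}(1)$ families, each with $O_{k,\eps}(1)$ parameters and degree $\poly(sn)$, such that every close $f$ is a member of one of them.
\end{lemma}
\begin{proof}
We build one family for each choice of descendants $Q_1',\dots,Q_k'$ of $Q_1,\dots,Q_k$. Let $\sigma_i$ be the separant of $Q_i'$. By Lemma~\ref{lem:simple} with $\mathcal R=\F[\vx]$, each close $f$ satisfies $Q_i'[f]_i=0$ and $\sigma_i[f]_i\neq0$ for all $i$, for at least one choice. Fix such a choice and such an $f$.

Let $\Delta=Csn$. By \eqref{eq:prolong}, total differentiation of $Q_i'$ with respect to $x_i$ gives an equation
\begin{equation}\label{eq:normal}
(\sigma_iY_C+N_i)[f]_i=0,\qquad\sigma_i,N_i\in\F[\vx,Y_0,\dots,Y_{C-1}],
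\end{equation}
of degree at most $C$ in $Y$ and at most $\Delta$ in $\vx$. There is a point $\xi\in\overline\F^k$ at which no $\sigma_i[f]_i$ vanishes. Put $\eta_i=1/\sigma_i[f]_i(\xi)$ and write $f=\sum_{|\ve|\leq d}c_{\ve}(\vx-\xi)^{\ve}$, where now $\ve\in\Z_{\geq0}^k$.

\paragraph{The parameters.}
Let $(t)_C=t(t-1)\cdots(t-C+1)$. Call an exponent $\ve$ with $|\ve|\leq d$ \emph{free} if $(e_i)_C=0$ in $\F$ for every $i$. In characteristic zero there are at most $C^k$ free exponents. In characteristic $p\geq\eps d$ there are at most $(C(1+d/p))^k\leq(C(1+1/\eps))^k$. The parameters of the family are $\xi$, $\eta$ and the $c_{\ve}$ with $\ve$ free.

\paragraph{The recurrence.}
Suppose $\ve$ is not free, and take the first $i$ with $(e_i)_C\neq0$. Then $e_i\geq C$. Put $\vh=\ve-C\mathbf 1_i$, where $\mathbf 1_i$ is the $i$-th unit vector. The coefficient of $(\vx-\xi)^{\vh}$ in \eqref{eq:normal} gives
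\begin{equation}\label{eq:recurrence}
c_{\ve}=-\frac{\eta_i}{(e_i)_C}\,\Psi_{\ve}.
\end{equation}
Here $\Psi_{\ve}$ is a polynomial in $\xi$ and the Taylor coefficients, determined by $\sigma_i$, $N_i$ and $\ve$. Each of its terms is a polynomial of degree at most $\Delta$ in $\xi$, times at most $C$ coefficients $c_{\ve_l}$. These have the form $\ve_l=\vh_l+j_l\mathbf 1_i$ with $\sum_l|\vh_l|\leq|\vh|$. All the $j_l$ are less than $C$, except that one factor may have $j_l=C$ and $|\vh_l|<|\vh|$. In particular $|\ve_l|<|\ve|$. So \eqref{eq:recurrence} recursively expresses each $c_{\ve}$ as a polynomial $\Gamma_{\ve}$ in the parameters, and $\Gamma_{\ve}$ does not depend on $f$.

\paragraph{The degree.}
Put $\omega(\ve)=\max(0,|\ve|-C+1)$ and $\psi(\ve)=\max(0,2\omega(\ve)-1)$. In each term above, $\omega(\ve)=|\vh|+1$, every $\omega(\ve_l)$ is less than $\omega(\ve)$, and $\sum_l\omega(\ve_l)\leq\omega(\ve)$. Whether none, one, or at least two of the $\omega(\ve_l)$ are positive, it follows that
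\[
\sum_l\psi(\ve_l)\leq2\omega(\ve)-2=\psi(\ve)-1.
\]
We deduce by induction that $\deg\Gamma_{\ve}\leq1+(\Delta+C)\psi(\ve)$. This is clear for free $\ve$. For other $\ve$, \eqref{eq:recurrence} bounds the degree by $1+\Delta+C+(\Delta+C)(\psi(\ve)-1)$, as required.

Thus $\Phi=\sum_{|\ve|\leq d}\Gamma_{\ve}\cdot(\vx-\xi)^{\ve}$ is a family of degree $\poly(sn)$ with $f$ as a member. Each $\Psi_{\ve}$ has polynomially many terms, and each $\Gamma_{\ve}$ has polynomial degree in constantly many variables. So $\Phi$ can be computed in polynomial time.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the characteristic is zero or greater than $p_0$, compute the families of Lemma~\ref{lem:families}. Otherwise $d\leq p_0/\eps$, and we use the single family whose parameters are the $\binom{d+k}k=O_{k,\eps}(1)$ coefficients of a polynomial of degree at most $d$. In both cases, every close polynomial is a member of one of the families.

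Let $\Phi$ be one of the families. For $\va\in S^k$ and $|\ve|<s$, let $\phi_{\va,\ve}(\vu)$ be the coefficient of $(\vx-\va)^{\ve}$ in $\Phi-P_{\va}$. List the zero patterns of these polynomials using Lemma~\ref{lem:patterns}. For each pattern $I$, consider the following linear system in an unknown $g\in\F[\vx]$ of degree at most $d$: the coefficient of $(\vx-\va)^{\ve}$ in $g-P_{\va}$ is zero for all $(\va,\ve)\in I$. If it has a unique solution and that solution is close, output it.

Suppose $f$ is close and is the member of $\Phi$ at the point $\vu$. Let $I$ be the zero pattern of $\vu$. Then $f$ solves the system for $I$. Any solution $g$ agrees with $P$ wherever $f$ does, so $f-g$ has multiplicity at least $s$ on more than a $d/(sn)$ fraction of the grid. By Lemma~\ref{lem:sz}, $g=f$. Hence $f$ is output.

Every step is deterministic and takes $\poly(sn)$ field operations, where the polynomial depends only on $k$ and $\eps$.
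\end{proof}

\section{The Johnson radius in every characteristic}\label{sec:johnson}

We run the Guruswami-Sudan argument~\cite{GS} inside a high power of the ideal of the grid. The notation of this section is independent of Section~\ref{sec:main}.

Let $z_i=\prod_{\theta\in S}(x_i-\theta)$, and let $N_l=\binom{l+k-1}{k-1}$ be the number of monomials of degree $l$ in $k$ variables. For positive integers $t$ and $h$, define
\[
U(t,h)=\operatorname{span}\{\vx^{\vu}\vz^{\ve}:\ 0\leq u_i<n\text{ for all }i,\quad t\leq|\ve|<t+h\}\subseteq\F[\vx].
\]

\begin{lemma}\label{lem:U}
The space $U(t,h)$ has dimension at least $n^khN_t$. Its elements have degree at most $n(t+h-1+k)$, and multiplicity at least $t$ at every point of $S^k$.
\end{lemma}
\begin{proof}
The spanning polynomials have distinct leading monomials $\vx^{\vu+n\ve}$, and $N_l$ is non-decreasing in $l$. This gives the dimension and the degree. Each $z_i$ vanishes on the grid, which gives the multiplicity.
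\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:johnson}]
We may assume $\sqrt{1-\delta}+\eps\leq1$. Set
\[
\beta=\sqrt{1-\delta}+\frac\eps2,\qquad m=\Bigl\lceil\frac{8k}\eps\Bigr\rceil,\qquad t=\Bigl\lceil\frac{8ksm}\eps\Bigr\rceil,\qquad H=\Bigl(\beta+\frac\eps4\Bigr)sm .
\]
Then $\eps/2\leq\beta\leq1$ and $d\leq\beta^2sn$.

\paragraph{Interpolation.}
Let $Y$ be a single variable. We look for $Q=\sum_jQ_j(\vx)Y^j$, where $0\leq j<H/(\beta^2s)$ and $Q_j\in U(t,h_j)$ with $h_j=\lceil H-j\beta^2s\rceil$. Comparing the sum with an integral gives
\[
\sum_jh_j\geq\frac{H^2}{2\beta^2s}\geq\Bigl(1+\frac\eps2\Bigr)\frac{sm^2}2.
\]
So there are at least $(1+\eps/2)\,n^kN_t\,sm^2/2$ unknowns.

For each $\va\in S^k$ and $0\leq j<m$, require
\[
\mult\bigl(Q^{[j]}(\vx,P_{\va}),\va\bigr)\geq t+s(m-j).
\]
For every $j$, the polynomial $Q^{[j]}(\vx,P_{\va})$ is an $\F[\vx]$-combination of $Q_0,Q_1,\dots$, so it already has multiplicity at least $t$. The requirement therefore costs at most $s(m-j)N_{t+sm}$ constraints. Moreover,
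\[
\frac{N_{t+sm}}{N_t}=\prod_{i=1}^{k-1}\Bigl(1+\frac{sm}{t+i}\Bigr)\leq\exp(\eps/8),\qquad\frac{m+1}m\leq\exp(\eps/8).
\]
The total number of constraints is at most $\exp(\eps/4)\,n^kN_t\,sm^2/2$. Since $\exp(\eps/4)<1+\eps/2$, a non-zero $Q$ exists.

\paragraph{Close codewords are roots.}
Let $\deg f\leq d$ and put $R=Q(\vx,f)$. By Lemma~\ref{lem:U} and the choice of $h_j$, the polynomial $R$ has degree at most $n(t+H+k)$, and multiplicity at least $t$ at every grid point. At a point of agreement, the expansion $R=\sum_jQ^{[j]}(\vx,P_{\va})(f-P_{\va})^j$ shows that the multiplicity is at least $t+sm$. If $R\neq0$, Lemma~\ref{lem:sz} gives $t+\alpha(f)sm\leq t+H+k$. Hence
\[
\alpha(f)\leq\beta+\frac\eps4+\frac\eps8<\sqrt{1-\delta}+\eps .
\]
So every polynomial that we must output satisfies $Q(\vx,f)=0$.

\paragraph{Finding the roots.}
Take an integer $\Delta=\poly(k,s,n,1/\eps)$ that exceeds both $d$ and $\deg_{\vx}Q$, and substitute $x_i=X^{\Delta^{i-1}}$. This keeps $Q$ non-zero and is injective on polynomials of degree at most $d$. The algorithm of Roth and Ruckenstein~\cite{RR} finds all roots in $\F[X]$ of degree less than $\Delta^k$ of the resulting bivariate polynomial. It uses a number of field operations and univariate root computations that is polynomial in the degrees. We undo the substitution and keep the polynomials with the required degree and agreement. All the objects involved have size $(2ksn/\eps)^{O(k)}$.
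\end{proof}

\section{Triangular systems of differential equations}\label{sec:triangular}

\begin{proof}[Proof of Lemma~\ref{lem:triangular}]
Implied constants in this proof depend only on $K$ and $C$.

A \emph{type} is a choice, for each $i$, of a descendant $A_i'$ of $A_i$ with respect to the block $Z_i$, whose separant $\sigma_i$ is a non-zero polynomial. There are $O(1)$ types. A tuple $g=(g_1,\dots,g_K)$ \emph{has} this type if $A_i'[g]=0$ and $\sigma_i[g]\neq0$ for all $i$. Every proper solution has some type: for each $i$, substitute $g_1,\dots,g_{i-1}$ in $A_i$ and apply Lemma~\ref{lem:simple} with $\mathcal R=\F[x]$.

\paragraph{A first-order system.}
Fix a type, and let $j_i<C$ be the order of $A_i'$. Put $R_i=(K-i+1)C$, and call the $Z_{i,j}$ with $j<R_i$ the \emph{state variables}. There are $O(1)$ of them. By \eqref{eq:prolong},
\[
\mathsf D^{R_i-j_i}A_i'=\sigma_iZ_{i,R_i}+N_i .
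\]
Both $\sigma_i$ and $N_i$ involve only $x$ and state variables. Indeed, their variables from block $i$ have order less than $R_i$, and those from a block $i'<i$ have order at most $C-1+R_i<R_{i'}$.

Put $\sigma=\prod_i\sigma_i$. On polynomials in $x$ and the state variables, define
\[
\Theta=\sigma\frac{\partial}{\partial x}+\sum_i\sum_{j<R_i-1}\sigma Z_{i,j+1}\frac{\partial}{\partial Z_{i,j}}-\sum_i\frac{\sigma}{\sigma_i}N_i\frac{\partial}{\partial Z_{i,R_i-1}} .
\]
If $g$ has our type, the chain rule gives $(\Theta G)[g]=\sigma[g]\cdot(G[g])'$ for every such polynomial $G$. Define
\[
G_{i,0}=Z_{i,0},\qquad G_{i,j+1}=\sigma\,\Theta G_{i,j}-2j\,G_{i,j}\,\Theta\sigma .
\]
By induction on $j$, every $g$ of our type satisfies
\[
g_i^{(j)}=G_{i,j}[g]\big/\sigma[g]^{2j}.
\]
The same induction shows that $G_{i,j}$ has degree $O(j+1)$ in the state variables and $O(jn)$ in $x$.

\paragraph{The first item.}
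Let $H$ have complexity at most $L$. Replace each $Z_{i,j}$ in $H$ by $G_{i,j}/\sigma^{2j}$, and multiply by $\sigma^{2L^2}$. The result $H^*$ is a polynomial that depends linearly on $H$. It has degree $O(L^2)$ in the $O(1)$ state variables and degree $O(L^2n)$ in $x$. So it has at most $L^{O(1)}n$ coefficients. If they all vanish, then $H[g]=0$ for every $g$ of our type. We impose these constraints for every type, which gives $L^{O(1)}n$ constraints in total.

\paragraph{The second item.}
Consider the polynomials of complexity at most $L$ that involve only $x$ and $Z_K$. They include the products of $1,x,\dots,x^{Ln}$ with the multilinear monomials in $Z_{K,0},\dots,Z_{K,L-1}$. So they form a space of dimension greater than $2^Ln$. For a large enough constant $L$, this exceeds the number of constraints in the first item. Any non-zero solution of those constraints in this space serves as $A$.

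For fixed $K,C,L$, all the computations involve polynomials with $O(n)$ coefficients and linear systems with $O(n)$ unknowns and constraints. They take time $\poly(n)$.
\end{proof}

\appendix

\section{Counting monomials}\label{sec:count}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
The simplex $\Sigma=\{y\in\mathbb R_{\geq0}^r:\wt(y)\leq r^3\}$ has volume $V$.

\paragraph{The first item.}
For a uniformly random $y\in\Sigma$, each $(j+1)y_j$ has mean $r^3/(r+1)$. So $|y|$ has mean at most $r^2(1+\ln r)$. By Markov's inequality, $|y|\leq(1+\gamma)r^2\ln r$ with probability at least $\frac\gamma{1+\gamma}-o(1)$, which exceeds $\gamma/2$ for large $r$. Rounding down the coordinates of such a point gives an element of $B$. Each element of $B$ arises from a set of volume at most $1$, so $|B|\geq\gamma V/2$.

\paragraph{The second item.}
To each vector being counted, attach the unit cube $\vb+[0,1)^{r-\ell}$ in the coordinates $\ell,\dots,r-1$. These cubes are disjoint and lie in the simplex $\wt(y)\leq r^3+\ell m+r^2$. That simplex has volume
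\[
\frac{\ell!\,(r^3+\ell m+r^2)^{r-\ell}}{(r-\ell)!\;r!}
\leq\ell!\,V\,r^{-2\ell}\exp\Bigl(1+\frac{\ell m}{r^2}\Bigr)
=O\bigl(r^{-\ell-\gamma\ell}V\bigr).
\]
Here we used $(r-\ell)!\geq r!/r^\ell$ and $\exp(m/r^2)\leq r^{1-\gamma}$.

\paragraph{The third item.}
Fix a positive integer $J$, and let $r\geq J$. Every vector being counted satisfies
\[
\exp\Bigl(\frac{r^3-\wt(\vb)+J(m-|\vb|)}{r^2}\Bigr)\geq1.
\]
Summing the left side over all of $\Z_{\geq0}^r$ bounds the count by
\[
\exp(r)\,r^{J(1-\gamma)}\prod_{j=1}^r\frac1{1-\exp(-(j+J)/r^2)} .
\]
For $z>0$ we have $1/(1-\exp(-z))\leq\exp(z)/z$. Also $\sum_{j=1}^r(j+J)/r^2\leq2$. So the product is at most
\[
\exp(2)\,\frac{r^{2r}J!}{(r+J)!}\leq\exp(2)\,J!\,\frac{r^{2r-J}}{r!}.
\]
Stirling's formula gives $\exp(r)=O(\sqrt r\cdot r^r/r!)$. Hence the count is $O_J(r^{1/2-\gamma J}V)$. Choosing $J>(\lambda+1)/\gamma$ completes the proof.
\end{proof}

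\end{document}
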